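# Negative-Weight Single-Source Shortest Paths: Deterministic, with Nearly Two Log-Factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm for Single-Source Shortest Paths with integer edge weights at least $-W$ that runs in time $O(m\log n\,(\log\log n)^2\log(nW))$. This is nearly a log-factor faster than the best previous deterministic algorithm. It matches the best randomized bound on sparse graphs and is within a factor $\log\log n$ of it on all graphs. The main new step recurses on subgraphs that barely overlap, and then thickens the overlaps layer by layer until merging becomes cheap.

As side results, we compute a minimum mean cycle in the same time, and we solve one-player energy games in deterministic near-linear time.

## 1 Introduction

The Single-Source Shortest Paths (SSSP) problem asks for the distances from one vertex of a weighted directed graph to all others. With negative weights, the classical bounds are $O(mn)$ by Bellman–Ford and $O(m\sqrt n\log W)$ by scaling [Gol95]. Here all weights are integers at least $-W$, with $W\ge2$.

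Bernstein, Nanongkai and Wulff-Nilsen [BNW22] gave the first near-linear algorithm. Bringmann, Cassis and Fischer [BCF23] reduced its nine log-factors to nearly three. They asked whether further log-factors can be removed, and whether randomness is needed.

Each question has since received a positive answer, but by different algorithms. Li, Mowry and Rao [LMR26] removed nearly one more log-factor using randomness. Haeupler, Jiang and Saranurak [HJS26] and Li [Li26] obtained deterministic near-linear time. Duong [Duo26] then matched the bound of [BCF23] deterministically. (For real weights, Hair, Li, Li and Zhang [HLLZ26] achieve randomized time $m^{1+o(1)}$.) This leaves the following question:

> *Can negative-weight SSSP be solved with nearly two log-factors and no randomness?*

### 1.1 Our Results

We show that it can. Throughout, we assume $m\ge n$.

**Theorem 1 (Negative-Weight SSSP).** *Given a directed graph $G$ and a source $s$, a deterministic algorithm finds a shortest path tree from $s$ or a negative cycle in time $O(m\log n\,(\log\log n)^2\log(nW))$.*

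The table lists running times divided by $\log(nW)$.

| Reference | Time per scaling step | Deterministic |
|---|---|---|
| [BCF23] | $(m+n\log\log n)\log^2n$ | no |
| [LMR26] | $(m+n\log\log n)\log n\log\log n$ | no |
| [Li26] | $(m+n\log\log n)\log^3n$ | yes |
| [Duo26] | $(m+n\log\log n)\log^2n$ | yes |
| Theorem 1 | $m\log n\,(\log\log n)^2$ | yes |

For $m=O(n)$ our bound equals that of [LMR26]. We fall short of beating randomized algorithms: for $m\ge n\log\log n$, [LMR26] is still faster by a factor $\log\log n$, and we remove neither of the last two log-factors.

In the next two results, $W$ bounds the absolute values of all weights.

#### 1.1.1 Minimum Cycle Mean

The mean of a cycle is its weight divided by its number of edges. Our scaling step never errs, so a search for the optimal mean costs nothing extra.

**Theorem 2 (Minimum Cycle Mean).** *A cycle of minimum mean can be found deterministically in time $O(m\log n\,(\log\log n)^2\log(nW))$.*

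#### 1.1.2 One-Player Energy Games

Suppose that weights measure energy consumption, so that negative cycles recharge a battery. The *minimum initial credit* of a vertex $v$ is the least $b\ge0$ such that some infinite walk from $v$ has all prefixes of weight at most $b$. It is $\infty$ if there is no such $b$. Known bounds for this problem include $O(n^2m)$ [CIP15] and $\widetilde O(n^\omega W^\omega)$ [FSV23]. We know of no earlier near-linear algorithm, even a randomized one.

**Theorem 3 (Minimum Initial Credit).** *The minimum initial credits of all vertices can be computed deterministically in time $m\log^{O(1)}(nW)$.*

### 1.2 Technical Overview

#### 1.2.1 The Framework

As in [BNW22, BCF23], scaling reduces SSSP to a restricted problem. Call a cycle $Z$ *low-mean* if $w(Z)<|Z|$.

**Theorem 4 (Restricted SSSP).** *Given a directed graph with integer weights at least $-1$, a deterministic algorithm finds a low-mean cycle, or a potential that makes all weights nonnegative, in time $O(m\log n\,(\log\log n)^2)$.*

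The algorithm recurses on vertex sets whose size or weak diameter $D$ is smaller [FHLRS25]. Following [HJS26, Li26, Duo26], these sets overlap. If the overlaps have width $x$, then about $D/x$ runs of Dijkstra's algorithm merge the recursive solutions.

There are $\Theta(\log n)$ levels of recursion, so a level may duplicate only a $1/\log n$ fraction of the graph. This leads to $x\le D/\log n$ and to $\log n$ runs per level, which is the factor we remove.

#### 1.2.2 Improvement 1: Thin Recursion, Thick Merging

We recurse with thin overlaps, but we do not merge right away. We first solve a layer of width about $2x$ around each boundary, then a layer of width about $4x$, and so on. For a well-chosen boundary, a layer of half the width needs twice as many runs but has, on average, half the volume. So all layers cost about the same.

After $O(\log\log n)$ doublings the overlaps are thick, and few runs on the whole set suffice. Only the thinnest layer enters the recursion.

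#### 1.2.3 Improvement 2: Choosing the Width Deterministically

Cutting off balls of relative size $2^{-\tau}$ makes $\tau$ units of progress and permits overlaps of width about $D/(\tau\log\log n)$. This trade-off goes back to Seymour [Sey95]; see also [BFHL25, LMR26].

Without random centers, one badly chosen tiny ball could impose a narrow width on the whole set while making almost no progress. We therefore grow balls for all $O(\log\log n)$ size classes at once, and stop when one class has covered enough volume. The classes of smaller balls are discarded. We also reweight vertices to bound the second moment of the number of overlaps, on which Improvement 1 depends.

The ordered merge, the three-way split around a heavy center and the accounting potential are adapted from [Li26, Duo26]. The two improvements above are our contribution.

### 1.3 Summary of Log Shaves

Compared with [Duo26]:

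- Layered merging and the new decomposition (Lemmas 9 and 11) replace a factor $\log n$ by $(\log\log n)^2$.
- Within a merge, all runs of Dijkstra's algorithm but the first use buckets (Lemma 7). This removes the additive $n\log\log n$ term.

### 1.4 Open Problems

1. *Can the factor $\log\log n$ that separates Theorem 1 from [LMR26] on denser graphs be removed?*
2. *Is time $o(m\log^2n)$ possible for polynomially bounded weights, even with randomness?*

### 1.5 Outline

Section 2 fixes notation and Section 3 proves Theorem 4. Sections 4, 5 and 6 prove Theorems 1, 2 and 3.

## 2 Preliminaries

Logarithms are binary, and graphs have no parallel edges. We use a word RAM whose words hold a vertex identifier or an edge weight.

**Potentials.** A potential $\phi$ defines the reduced weights $w(u,v)+\phi(u)-\phi(v)$. These have the same cycle weights and the same shortest paths as $w$. The potential is *valid* on $X$ if all reduced weights in $G[X]$ are nonnegative. We call $X$ *solved* if we know such a potential. Subsets of solved sets are solved.

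**Priority queues.** Thorup's deterministic integer priority queue [Tho04] supports insertion and key decrease in constant time, and deletion in time $O(\log\log n)$. We also use it for sorting. If all keys in a run of Dijkstra's algorithm lie in an integer interval of length $K$, then buckets give time $O(m+K)$ [Dia69].

**Volumes and lengths.** Let $\deg(v)$ be one plus the number of edges incident to $v$, and let $\operatorname{vol}(X)=\sum_{v\in X}\deg(v)$. Degrees always refer to the whole graph.

Besides its weight, each edge has a positive integer *length* $\ell(e)$. Distances and balls refer to lengths. A set $X$ has *weak diameter* at most $D$ if $\operatorname{dist}_G(u,v)\le D$ for all $u,v\in X$.

**Definition 5 (Padded Cover).** A sequence $(Y_1,\dots,Y_q)$ of sets with union $X$ is an *$x$-padded cover* of $X$ if every walk $v_0,\dots,v_r$ in $G[X]$ of length at most $x$ admits indices $i_0\le\dots\le i_r$ with $v_s\in Y_{i_s}$ for all $s$. The *volume* of the cover is $\sum_i\operatorname{vol}(Y_i)$.

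Every cover is $0$-padded. Intersecting all sets with $X'\subseteq X$ gives an $x$-padded cover of $X'$. Replacing a set by an $x$-padded cover of that set preserves the property.

## 3 SSSP on Restricted Graphs

In this section we prove Theorem 4. We first show how to merge a padded cover (Section 3.1) and how to thin a cover for the recursion (Section 3.2). We then construct the decomposition (Section 3.3) and assemble the algorithm (Section 3.4).

If there is a negative loop, we return it. Otherwise we delete all loops. We add a hub vertex with edges of weight $n$ to and from all $n$ original vertices. A cycle through the hub has $j+2$ edges and weight at least $2n-j$ for some $j\le n-1$, so it is not low-mean.

Set $\ell(e)=w(e)+2$. The graph now has diameter at most $D^*$, the least power of two that is at least $2n+4$. We fix the parameters
$$M=\operatorname{vol}(V),\qquad \Lambda=\lceil\log(MD^*)\rceil,\qquad k=\lceil\log\Lambda\rceil,$$
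and let $L$ be the least power of two that is at least $\max\{k,4\}$. Thus $M=O(m)$, $\Lambda=\Theta(\log n)$ and $L=\Theta(\log\log n)$.

**Lemma 6 (Long Walks).** *Let $X$ have weak diameter at most $D$. From a walk $P$ in $G[X]$ with $w(P)\le0$ and $\ell(P)>2D$, we can find a low-mean cycle in time $O(|P|+mL)$.*

*Proof.* We have $|P|=(\ell(P)-w(P))/2>D$. Dijkstra's algorithm finds a path of length, and hence weight, at most $D$ from the end of $P$ to its start. The resulting closed walk has weight at most $D$ and more than $D$ edges. Decompose it into cycles. One of them is low-mean. ∎

As soon as a low-mean cycle is found, the whole algorithm stops. Below, "solve" includes this outcome, and we omit its one-time cost $O(mL)$.

### 3.1 Merging a Padded Cover

**Lemma 7 (Merging).** *Let $X$ have weak diameter at most $D$. Suppose we are given an $x$-padded cover of $X$ by solved sets, of volume $I$, where each vertex has a sorted list of the sets containing it. Then we can solve $X$ in time $O\big(I\cdot(\frac D{x+1}+L)\big)$.*

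*Proof.* Build a graph $A$ with a node $(v,i)$ for each $v\in Y_i$, and with two kinds of edges:

- Each copy of $v$ has an edge of weight $0$ to the next copy of $v$.
- For each edge $(u,v)$ of $G[X]$ and each copy $(u,i)$, there is an edge of weight $w(u,v)$ to the first copy $(v,j)$ with $j\ge i$, if it exists.

Scanning the two lists of every edge takes total time $O(I)$. No edge decreases the index, and the nodes of index $i$ induce $G[Y_i]$. Hence $A$ has no negative cycle.

Let $h(a)$ be the minimum weight of a possibly empty walk in $A$ that ends at $a$. We compute $h$ one index at a time, by Dijkstra's algorithm with the given potentials, in time $O(IL)$. It is a valid potential for $A$. Its values lie in $[-I,0]$, because all weights are at least $-1$.

Start with $d(v)=0$ for all $v\in X$. A *round* consists of three steps:

1. Give every copy of $v$ the label $d(v)$, and run Dijkstra's algorithm on $A$ from these labels, using the potential $h$.
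2. Set $d(v)$ to the least label of a copy of $v$.
3. Relax every edge of $G[X]$ once.

Each $d(v)$ is the weight of a walk in $G[X]$ ending at $v$. By recording all improvements, we can output this walk within the time spent so far. If $d(v)\le-|X|$ after some round, then its walk contains a negative cycle, and we stop. Otherwise all keys in the next round lie in $[-|X|,I]$. So a round takes time $O(I)$ with buckets.

Every walk of length at most $x$ lifts to $A$. Therefore a round propagates labels along any such walk followed by one more edge. A walk of length at most $2D$ splits greedily into at most $\lfloor 2D/(x+1)\rfloor+1$ pieces of this form. After that many rounds, $d(v)\le w(P)$ for every walk $P$ in $G[X]$ that ends at $v$ and has $\ell(P)\le2D$.

If $d$ is now valid, we are done. Otherwise some edge has $d(u)+w(u,v)<d(v)\le0$. The walk of $u$, extended by this edge, then has negative weight and length greater than $2D$. Lemma 6 applies. ∎

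### 3.2 Thin Recursion, Thick Merging

**Definition 8 (Carving).** A *$g$-carving* of $X$ is a sequence of $q\le|X|$ functions $f_j\colon U_j\to\{0,\dots,g+1\}$, where $U_1=X$ and $U_{j+1}=U_j\setminus f_j^{-1}(0)$. Each $f_j$ is of one of two kinds:

- *outward:* $f_j(v)\le f_j(u)+\ell(u,v)$ for all edges $(u,v)$ of $G[U_j]$;
- *inward:* $f_j(u)\le f_j(v)+\ell(u,v)$ for all edges $(u,v)$ of $G[U_j]$.

The $j$-th *core* is $f_j^{-1}(0)$, the *shell* is $S_j=f_j^{-1}(\{1,\dots,g\})$, and their union is the *ball* $B_j$. Let $\mu(v)$ be the number of shells containing $v$. The *load* of the carving is $Q=\sum_v\deg(v)\mu(v)^2$.

We store $f_j$ only on $B_j$. Note that the cores are disjoint.

**Lemma 9 (Thinning).** *Let $X$ have volume $N$ and weak diameter at most $D$, and let $g$ be a power of two with $4\le g\le D/L$. From a $g$-carving of load $Q$ we can compute sets $C_0,\dots,C_q$ with union $X$ such that:*

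1. *$C_j\subseteq B_j$ for $j\ge1$, and $C_0$ meets no core;*
2. *$\sum_j\operatorname{vol}(C_j)\le N+Q/(16L\Lambda)$.*

*Once all $C_j$ are solved, we can solve $X$. Both steps take time $O\big(\frac Dg(N+LQ)\big)$.*

*Proof.* Let $p\ge2$ be the least integer with $4p\,2^{-p}\le1/(16L\Lambda)$, so that $p=O(L)$. Write $g=2^\gamma$, and put
$$i_0=\max\{0,\gamma-p\},\qquad i_1=\gamma-2,\qquad x_i=2^i-1.$$
Let $\omega(S)=\sum_{v\in S}\deg(v)\mu(v)$. Then $\sum_j\omega(S_j)=Q$.

**Choosing the boundaries.** For an integer $r\in(g/4,3g/4]$ and $i_0\le i\le i_1$, define the layer
$$A_{j,i}(r)=\{v\in U_j: r-x_i<f_j(v)\le r+x_i\}\subseteq S_j,$$
and let $F_j(r)=\sum_{i=i_0}^{i_1}2^{-i}\omega(A_{j,i}(r))$.

A vertex lies in $A_{j,i}(r)$ for fewer than $2^{i+1}$ of the $g/2$ values of $r$. So the average of $F_j$ is at most $4p\,\omega(S_j)/g$. Let $r_j$ minimize $F_j$, and write $A_{j,i}=A_{j,i}(r_j)$. Then
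$$\sum_j\sum_{i=i_0}^{i_1}2^{-i}\omega(A_{j,i})\le\frac{4pQ}{g}.\tag{1}$$
The function $F_j$ is a step function with $O(p|S_j|)$ breakpoints. Sorting and sweeping them finds all $r_j$ in time $O(N+L^2Q)$.

**The children.** Let $R_1=X$, and define
$$R_{j+1}=\{v\in R_j:f_j(v)>r_j\},\qquad C_j=\{v\in R_j:f_j(v)\le r_j+x_{i_0}\},\qquad C_0=R_{q+1}.$$
By induction $R_j\subseteq U_j$, and Property 1 follows.

The sets $R_j\setminus R_{j+1}$, together with $C_0$, partition $X$. All other vertices of $C_j$ lie in $A_{j,i_0}$, which is empty if $i_0=0$. If $i_0>0$, then $2^{i_0}=2^{-p}g$, and (1) gives $\sum_j\operatorname{vol}(A_{j,i_0})\le4p\,2^{-p}Q$. This proves Property 2.

**Thickening.** Let $Z_{j,i}=A_{j,i}\cap R_j$.

> **Claim 10.** *Let $\mathcal Y$ be an $x_i$-padded cover of $R_{j+1}$. If $f_j$ is outward, then $(\mathcal Y,Z_{j,i},C_j)$ is an $x_i$-padded cover of $R_j$. If $f_j$ is inward, then so is $(C_j,Z_{j,i},\mathcal Y)$.*
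>
> *Proof.* Let $f_j$ be outward, and take a walk in $G[R_j]$ of length at most $x_i$. Cut it just before its first vertex with $f_j\le r_j$, and just before its first vertex with $f_j\le r_j-x_i$. This gives three possibly empty parts.
>
> The first part lies in $R_{j+1}$, where $\mathcal Y$ provides indices. Along the walk, $f_j$ never rises more than $x_i$ above an earlier value. Hence the second part lies in $Z_{j,i}$. The third part has $f_j\le r_j$, so it lies in $C_j$. For inward $f_j$, read the walk backwards. ∎

For $j=q+1,q,\dots,1$ we construct an $x_{i_1}$-padded cover $\mathcal Y_j$ of $R_j$ by solved sets. Start with $\mathcal Y_{q+1}=(C_0)$.

Suppose $\mathcal Y_{j+1}$ is available. The layer $Z_{j,i_0}\subseteq C_j$ is already solved. For $i=i_0,\dots,i_1-1$, take the cover from Claim 10, intersect it with $Z_{j,i+1}$, and solve $Z_{j,i+1}$ by Lemma 7. Then let $\mathcal Y_j$ be the cover from Claim 10 for $i=i_1$. At the end, solve $X$ by applying Lemma 7 to $\mathcal Y_1$.

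**Running time.** Sets are only added at the two ends of the cover, so the sorted lists are maintained in constant time per insertion. A vertex lies in at most $\mu(v)+1$ balls, and hence in at most $2\mu(v)+3$ sets of any of these covers. The cover used for $Z_{j,i+1}$ therefore has volume at most $5\omega(A_{j,i+1})$.

Since $D/2^i\ge L$, solving this layer takes time $O(D2^{-i}\omega(A_{j,i+1}))$. By (1), all layers together take time $O(DLQ/g)$, plus $O(L)$ per ball. The last merge has volume $O(N+Q)$ and takes time $O(\frac Dg(N+Q))$. ∎

### 3.3 The Decomposition

Let $D_0=2^{k+9}L=O(L\log n)$.

**Lemma 11 (Decomposition).** *Let $X$ be a nonempty set of volume $N$, and let $D>D_0$ be a power of two. In time $O(LN)$ we can find one of the following.*

- *Heavy center: a vertex whose out-ball and in-ball of radius $D/16$ in $G[X]$ both have volume at least $N/4$.*
- *Light carving: a power of two $\tau\in[4,2^k]$, a number $\alpha\in[N/L,4N/3]$, and a $g$-carving with $g=D/(128L\tau)$ and load at most $6\alpha$. Moreover, vertices of total volume at least $\alpha/2$ lie in a core and in no ball of volume greater than $2^{-\tau/2}N$.*

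**The Algorithm.** Put $\Delta=D/(16L)$. For $1\le i\le k$ let
$$\tau_i=2^i,\qquad\theta_i=2^{-\tau_i}N,\qquad\rho_i=(k-i)\Delta,\qquad g_i=\Delta/(8\tau_i).$$
The algorithm accepts balls one at a time, each in a *class* $i\in\{2,\dots,k\}$. For every class it maintains:

- the set $X_i$, which is $X$ without the accepted cores of classes at most $i$;
- the number $\mu_i(v)$ of accepted class-$i$ shells containing $v$, and the weight $\omega_i(v)=\deg(v)(1+\mu_i(v))$;
- a counter $\alpha_i$, initially $0$.

We represent the sets $X_i$ by storing, for each vertex, the least class of a core containing it.

**Algorithm 1: Search$(c,\text{direction})$.** For $i=k,k-1,\dots,2$:

1. Let $B(r)$ denote the ball of radius $r$ around $c$ in $G[X_i]$, in the given direction. Explore these balls on demand with Dijkstra's algorithm. As soon as the settled volume reaches $\theta_{i-1}$, *abandon* class $i$ and continue with the next class.
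2. Set $r=\rho_i$. While some $x\in\{1,\dots,g_i\}$ violates
$$\omega_i(B(r+x))\le\Big(1+\frac{x}{4g_i}\Big)\omega_i(B(r)),\tag{2}$$
increase $r$ by the least such $x$.
3. Return class $i$, the core $B(r)$ and the shell $B(r+g_i)\setminus B(r)$.

If all classes are abandoned, the search *fails*.

**Algorithm 2: Decompose$(X,D)$.** While $\alpha_i<N/L$ for all classes:

1. Pick any $c\in X_k$. Run the outward and the inward search from $c$, alternating their elementary steps, until one returns or both fail.
2. If both fail, output $c$ as a heavy center and stop.
3. Otherwise accept the returned ball, say of class $i$. Add $\omega_i(\text{core})$ to $\alpha_i$, and update $\mu_i$ and $X_i,\dots,X_k$.

Inside the loop, the cores have total volume at most $\sum_i\alpha_i<N$. So a center $c\in X_k$ always exists.

By (2), the class-$i$ shells have total volume at most $\alpha_i/4$. In other words, $\sum_v\deg(v)\mu_i(v)\le\alpha_i/4$. The class-$i$ cores are disjoint, so
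$$\omega_i(X)\le N+\alpha_i/4,\qquad\operatorname{vol}(\text{class-}i\text{ cores})\ge3\alpha_i/4.\tag{3}$$
In particular $\alpha_i\le4N/3$ and $\omega_i(X)\le2N$.

**Lemma 12 (Analysis of Algorithm 1).** *A search that fails takes time $O(LN)$ and certifies that the ball of radius $D/16$ in $G[X]$ has volume at least $N/4$. A search that returns a class-$i$ core $K$ takes time $O(L\,\omega_i(K))$.*

*Proof.* We claim that $\operatorname{vol}(B(\rho_i))\ge\theta_i$ whenever class $i$ is entered. For $i=k$ this holds because $\theta_k\le1$.

Assume it holds for $i$. For $0\le x\le g_i$ we have $1+x/(4g_i)\ge(5/4)^{x/g_i}$. So, throughout Step 2,
$$2N\ge\omega_i(B(r))\ge(5/4)^{(r-\rho_i)/g_i}\,\theta_i.$$
As $\tau_i\ge4$, this gives $(r-\rho_i)/g_i\le(\tau_i+1)/\log(5/4)\le4\tau_i$. Every settled vertex is thus within distance $r+g_i\le\rho_i+\Delta=\rho_{i-1}$.

If class $i>2$ is abandoned, the claim for $i-1$ follows from $X_i\subseteq X_{i-1}$. If class $2$ is abandoned, the ball of radius $\rho_1\le D/16$ in $G[X]$ has volume at least $\theta_1=N/4$.

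For the running time, note that (2) needs testing only at distances where a vertex is settled. We abandon a class before scanning the edges of the vertex that reaches the threshold. An abandoned class $i$ therefore costs $O(1+L\theta_{i-1})$, which gives the bound for a failed search.

If class $i$ returns, it costs $O(L\,\omega_i(K))$ by (2). The earlier classes cost $O(k+L\theta_i)$ in total, and $\omega_i(K)\ge\max\{1,\theta_i\}$. ∎

*Proof of Lemma 11.* Alternating two searches at most doubles the cost of the one that returns. By Lemma 12, the total time is $O(LN+L\sum_i\alpha_i)=O(LN)$, and any heavy center that is output is correct.

Otherwise, let $i^*$ be the class whose counter ended the loop. Put $\alpha=\alpha_{i^*}$, $\tau=\tau_{i^*}$ and $g=g_{i^*}$. All other counters are smaller than $\alpha$.

*The carving.* Discard the balls of classes above $i^*$, and keep the others in the order of their acceptance. Suppose the $j$-th kept ball has class $i$ and radius $r$. Define
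$$f_j(v)=\min\{g+1,\ \max\{0,d(v)-r\}\},$$
where $d$ is the distance from or to its center in $G[X_i]$ at the time of acceptance. The search has determined these values, because $g\le g_i$.

The set $U_j$ excludes all earlier cores of classes at most $i^*$. It is therefore contained in the set $X_i$ of that time. So the restrictions of the functions $f_j$ to the sets $U_j$ form a $g$-carving.

Apply (2) with $x=g=2^{i-i^*}g_i$. With weights taken at the time of acceptance, we get
$$\sum_{j\text{ of class }i}\omega_i(S_j)\le2^{i-i^*}\alpha/4.\tag{4}$$

*The load.* Let $\nu_i(v)$ be the number of class-$i$ shells $S_j$ of the carving that contain $v$. When the $s$-th of these was accepted, $\omega_i(v)$ was at least $s\deg(v)$. Hence (4) implies $\sum_v\deg(v)\nu_i(v)^2\le2^{i-i^*}\alpha/2$. Since $\mu=\sum_i\nu_i$, Minkowski's inequality yields
$$Q\le\Big(\sum_{s\ge0}\sqrt{2^{-s}\alpha/2}\Big)^2\le6\alpha.$$

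*Progress.* For a ball of class $i^*$, the set $U_j$ equals $X_{i^*}$ at the time of acceptance. So the restriction does not change its core. By (3), these cores have total volume at least $3\alpha/4$. By (4), the shells $S_j$ of lower classes have total volume at most $\alpha/4$.

Thus core vertices of total volume at least $\alpha/2$ lie only in balls of class $i^*$. Each such ball has volume below $\theta_{i^*-1}=2^{-\tau/2}N$. ∎

### 3.4 Proof of Theorem 4

We call the following procedure on $(V,D^*)$. In every call, $X$ has weak diameter at most $D$. Empty children are skipped.

**Algorithm 3: Solve$(X,D)$.**

1. If $D\le D_0$, apply Lemma 7 to the $0$-padded cover by singletons, and return.
2. Run Decompose$(X,D)$.
3. *Light case.* Apply Lemma 9 to the carving. Solve each $C_j$ recursively with parameter $D$, and then solve $X$.
4. *Heavy case, with center $c$.* Let $f^+(v)=\min\{\Delta+1,\max\{0,\operatorname{dist}_{G[X]}(c,v)-D/16\}\}$, and define $f^-$ in the same way from distances to $c$.
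   - Apply Lemma 9 to the $\Delta$-carving $(f^+)$ of $X$, obtaining $C_0,C_1$.
   - Apply it to the $\Delta$-carving $(f^-|_{C_1})$ of $C_1$, obtaining $C_0',C_1'$.
   - Recurse on $(C_0,D)$, $(C_0',D)$ and $(C_1',D/2)$. Then solve $C_1$, and then $X$.

Since $D>D_0$, the widths satisfy the hypothesis of Lemma 9. Every vertex of $C_1'$ is within distance $D/16+\Delta$ of $c$ in both directions, so $C_1'$ has weak diameter at most $D/2$. Correctness now follows from Lemmas 7 and 9.

For the running time, define the *gain* of a call with volume $N$ and children $(C,D_C)$ as
$$\Gamma=\sum_C\operatorname{vol}(C)\log\frac{ND}{\operatorname{vol}(C)D_C}.$$
All terms are nonnegative. Define its *excess* as $E=\sum_C\operatorname{vol}(C)-N$.

**Lemma 13 (Progress of Algorithm 3).** *Every call with $D>D_0$ satisfies $\Gamma\ge N/L$ and $E\le\Gamma/(2\Lambda)$. Apart from its recursive calls, it takes time $O(L^2\Gamma)$.*

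*Proof.* In the light case, vertices of volume at least $\alpha/2$ lie in children of volume at most $2^{-\tau/2}N$. Hence $\Gamma\ge\tau\alpha/4\ge N/L$. The load is at most $6\alpha\le8N$, so $E\le N/(2L\Lambda)$. As $N\le L\alpha$, the time is
$$O\big(LN+\tau L(N+L\alpha)\big)=O(L^2\tau\alpha)=O(L^2\Gamma).$$

In the heavy case, $C_0$ avoids the out-ball of $c$, and $C_0'$ avoids its in-ball. Both therefore have volume at most $3N/4$. The third child has parameter $D/2$. So $\Gamma\ge N\log(4/3)\ge N/L$. Both carvings have load at most $N$, which gives $E\le N/(8L\Lambda)$ and time $O(L^2N)$. ∎

*Proof of Theorem 4.* Let $\Psi(X,D)=\operatorname{vol}(X)\log(\operatorname{vol}(X)D)\ge0$. For every call with $D>D_0$,
$$\sum_C\Psi(C,D_C)=(N+E)\log(ND)-\Gamma\le\Psi(X,D)+E\Lambda-\Gamma\le\Psi(X,D)-\Gamma/2.$$
So the recursion is finite, and the gains sum to at most $2\Psi(V,D^*)\le2M\Lambda$. These calls take total time $O(L^2M\Lambda)$.

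The excesses sum to at most $M$, so the base cases have total volume at most $2M$. They take time $O(MD_0)=O(LM\Lambda)$. The overall time is $O(m\log n\,(\log\log n)^2)$. ∎

## 4 SSSP on General Graphs

We use the scaling reduction in the form given in [BCF23], and include its short proof. Let $T$ denote the running time of Theorem 4.

**Lemma 14 (One-Step Scaling).** *If all weights exceed $-3B$ for an integer $B\ge1$, then in time $O(T)$ we can find a negative cycle or a potential under which all weights exceed $-2B$.*

*Proof.* Apply Theorem 4 to the weights $\hat w=\lceil w/B\rceil+1\ge-1$. A low-mean cycle has $\sum_e\lceil w(e)/B\rceil<0$, so it is negative under $w$. If $\phi$ is valid for $\hat w$, then $B\phi$ is the desired potential, because $w>B(\hat w-2)$. ∎

*Proof of Theorem 1.* Multiply all weights by $4n$. Starting with $B=2nW$, apply Lemma 14 repeatedly, replacing $B$ by $\lceil2B/3\rceil$ each time. After $O(\log(nW))$ steps we have found a negative cycle or completed the step with $B=2$.

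In the second case, all reduced weights are at least $-3$. There is then no negative cycle, since its weight would be at most $-4n$. Raise all negative reduced weights to $0$ and run Dijkstra's algorithm from $s$. Every simple path gains less than $3n$. Before this change, any two paths with the same ends and different weights differed by at least $4n$. So the resulting tree is a shortest path tree of $G$. ∎

Adding a source with weight-$0$ edges to all vertices makes Theorem 1 return a valid potential or a negative cycle.

## 5 Minimum Cycle Mean

We interleave scaling with a search for the optimal value, as in the idealized threshold algorithm of [BCF23].

*Proof of Theorem 2.* We may assume that $G$ has a cycle. Multiply all weights by $6n^2$, so that distinct cycle means differ by at least $6$. We maintain integers $\lambda_1\le\lambda_2$, a potential under which all weights are at least $\lambda_1$, and a cycle of mean at most $\lambda_2$. Initially $\lambda_2=-\lambda_1=6n^2W$, and the cycle is arbitrary.

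While $\lambda_2-\lambda_1\ge6$, let $B=\lfloor(\lambda_2-\lambda_1)/6\rfloor$ and $\lambda=\lambda_1+3B-1$. Subtract $\lambda$ from all reduced weights and apply Lemma 14.

- A negative cycle has original mean below $\lambda$. We keep it and set $\lambda_2=\lambda$.
- A potential allows us to increase $\lambda_1$ by $B$.

In both cases the gap shrinks by at least a twelfth. After $O(\log(nW))$ steps it is at most $5$. Every cycle has mean at least $\lambda_1$, so the current cycle is optimal. ∎

## 6 One-Player Energy Games

### 6.1 Padded Covers of Small Diameter

We need a padded cover by sets of small weak diameter. Covers of this kind appear in [HJS26, Li26]. For completeness, we derive one from Section 3.

**Lemma 15 (Padded Cover).** *Given positive integer lengths and an integer $D\ge1$, in time $m\log^{O(1)}n$ we can compute an $x$-padded cover of $V$ of volume $O(m)$ whose sets have weak diameter at most $D$, where $x+1\ge D/\log^{O(1)}n$.*

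*Proof.* Round $D$ down to a power of two. If $D\le D_0$, use singletons and $x=0$.

Otherwise, run Algorithm 3 on $(V,D)$, but omit all merges and output each set $C_1'$ instead of recursing on it. The construction of the children uses neither the weights nor the diameter of $X$. By Claim 10 with $i=i_0$, where $Z_{j,i_0}\subseteq C_j$, the suitably ordered children form an $x_{i_0}$-padded cover. Here $x_{i_0}+1\ge2^{-p}g\ge D/\log^{O(1)}n$.

Substituting these covers into one another gives the result. The bounds on volume and time follow as in Section 3.4, with $D$ and $D/2$ replaced by $2$ and $1$ in $\Psi$. ∎

### 6.2 Saturating the Negative Cycles

In the next lemma, $t$ can be read as the charge of a battery of capacity $b$.

**Lemma 16 (Saturation).** *Let $b\ge1$ and $w$ be integral and bounded by $(nW)^{O(1)}$ in absolute value. Suppose that an unknown function $z\ge0$ satisfies $z(v)\ge\min\{3b,z(u)-w(u,v)\}$ on all edges. In time $m\log^{O(1)}(nW)$ we can compute $t\colon V\to\{0,\dots,b\}$ with $t\le z$ and*
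$$t(v)\ge\min\{b,\ t(u)-w(u,v)-\sigma\}\quad\text{on all edges}\tag{5}$$
*for $\sigma=1$.*

*Proof.* The function $t=0$ satisfies (5) when $\sigma$ is a large enough power of two. It suffices to show how to pass from $2\sigma$ to $\sigma$.

Delete the edges that enter vertices with $t=b$. On the remaining edges, $\tilde w(u,v)=w(u,v)+t(v)-t(u)$ is at least $-2\sigma$. The function $\tilde z=z-t\ge0$ satisfies
$$\tilde z(v)\ge\min\{2b,\ \tilde z(u)-\tilde w(u,v)\}.\tag{6}$$
We will find $\tilde t\le\tilde z$ with values in $\{0,\dots,b\}$ that satisfies (5) for $\tilde w$. Then $\min\{b,t+\tilde t\}$ is the desired function.

Start with $\tilde t=0$. To *relax* an edge $(u,v)$ with weight $c$ means to raise $\tilde t(v)$ to $\min\{b,\tilde t(u)-c\}$, if this is larger. For $c\ge\tilde w(u,v)$, this preserves $\tilde t\le\tilde z$ by (6). Given a valid potential $\phi$, one run of Dijkstra's algorithm, in decreasing order of $\tilde t+\phi$, relaxes edges until nothing changes.

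*Step 1.* Apply Lemma 15 with $\ell=\tilde w+3\sigma$ and $D=b$. Run Theorem 1 with weights $\tilde w$ on each set of the cover.

If a set contains a negative cycle, set $\tilde t=b$ on all of it. This preserves $\tilde t\le\tilde z$. Indeed, by (6), some vertex of the cycle has $\tilde z\ge2b$. It reaches every vertex of the set by a path of length at most $b$, so (6) gives $\tilde z\ge b$ on the set.

*Step 2.* Repeat the following $\lfloor4b/(x+1)\rfloor+1$ times, with weights $\tilde w$. Go through the sets in order. If the current set has a valid potential, relax its edges until nothing changes. In either case, then relax all edges that leave its vertices. As in Lemma 7, this propagates values along every single edge and along every walk of length at most $4b$.

We claim that every cycle that is negative under $\tilde w+\sigma$ now contains a vertex with $\tilde t=b$. Traverse the cycle once, and let $v$ be the endpoint of a prefix of minimum weight under $\tilde w+\sigma$. Then every walk along the cycle that ends at $v$ has nonpositive weight under $\tilde w+\sigma$.

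Let $P$ be such a walk with $h=\lceil b/\sigma\rceil$ edges. Then $\ell(P)\le2\sigma h$, which is at most $4b$ unless $h=1$. Moreover, $\tilde w(P)\le-b$, and all suffixes of $P$ have nonpositive weight under $\tilde w$. Propagating along $P$ therefore gives $\tilde t(v)=b$.

*Step 3.* Delete the edges that enter vertices with $\tilde t=b$. By the claim, no cycle that is negative under $\tilde w+\sigma$ remains. Compute a valid potential by Theorem 1, and relax with weights $\tilde w+\sigma$ until nothing changes. Now (5) holds. ∎

### 6.3 Proof of Theorem 3

We use the positional determinacy of energy games [BFLMS08]. The credit of $v$ is finite exactly if $v$ reaches a cycle of nonpositive weight. In that case it is attained by a *lasso*: a simple path followed by repetitions of such a cycle, with at most $n$ distinct edges in total.

Let $e$ and $e'$ be the credits for the weights $w$ and $w'=8nw-2$. A cycle with $w\le0$ is negative under both $w'$ and $w'+1$. All other cycles are positive under $w'$. So Theorem 1, applied with $w'$ to each strongly connected component, identifies the vertices of infinite credit. We delete them.

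The maximum prefix weight of a lasso occurs within its first $n$ edges. Hence
$$8ne-2n\le e'\le8ne\le8n^2W.$$

Reverse all edges. Then $e'(v)\le\max\{0,e'(u)+w'(u,v)\}$ on every edge. Call a function $y\ge0$ *admissible* if $y(v)\le\max\{0,y(u)+w'(u,v)+1\}$ on every edge.

Every admissible $y$ satisfies $y\le8ne$. To see this, unroll the inequality along an optimal lasso for $w$. Its prefixes have weight at most $8ne(v)$ under $w'+1$. The remaining term tends to $-\infty$, because the cycle is negative under $w'+1$.

We maintain an admissible $y$ and an integer $\beta$ with $e'-y\le\beta$. Initially $y=0$ and $\beta=8n^2W$. While $\beta\ge3$, put
$$b=\lfloor\beta/3\rfloor,\qquad w_y(u,v)=w'(u,v)+y(u)-y(v),\qquad z=\beta-e'+y\ge0.$$
If $e'(v)=0$, then $z(v)\ge3b$. Otherwise $z(v)\ge z(u)-w_y(u,v)$ for every edge $(u,v)$. So Lemma 16 applies to $w_y$ and returns a function $t$.

Replace $y$ by $y+b-t\ge y$. The new function is admissible: if $t(v)=b$, then $y(v)$ is unchanged, and otherwise (5) gives the required inequality. Since $t\le z$, we may replace $\beta$ by $\beta-b$.

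After $O(\log(nW))$ iterations we have $\beta\le2$. Then $8ne-2n-2\le y\le8ne$, and so $e=\lceil y/(8n)\rceil$. ∎
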